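# CM points and the Bloch–Beilinson conjecture for zero-cycles in analytic rank at most one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E,E'$ be elliptic curves over $\mathbf Q$ of analytic rank at most one. We prove that the image of $E(\mathbf Q)\otimes E'(\mathbf Q)$ in $\mathrm{CH}_0(E\times E')$ is finite, as the Bloch–Beilinson conjecture predicts. More generally, we prove the componentwise conjecture of Gazaki and Love for every product of curves whose Jacobians are built from weight two newforms of analytic rank at most one. There are two new ingredients. First, Galois orbits of pairs of CM points with the same CM field contribute nothing to the rational Albanese kernel of $X_0(N)\times X_0(N)$. Second, two half-integral weight forms supported on the same nontrivial square class have a common nonzero squarefree coefficient.

## 1. Introduction

For a smooth projective variety $Z$ over $\mathbf Q$, let $F^2(Z)\subset \mathrm{CH}_0(Z)$ be the group of zero-cycles of degree zero with trivial Albanese image. Bloch and Beilinson conjectured that $F^2(Z)$ is torsion [Be]. This is not known for any surface with $p_g>0$.

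For a product of curves $Z=C_1\times\dots\times C_n$, put
$$F^2(Z)_{\rm comp}=F^2(Z)\cap \mathrm{im}\big(\mathrm{CH}_0(C_1)\otimes\dots\otimes \mathrm{CH}_0(C_n)\xrightarrow{\ \times\ } \mathrm{CH}_0(Z)\big).$$
Gazaki and Love isolated the following part of the conjecture.

**Conjecture** ([GL1, Conjecture 1.5]). *The group $F^2(Z)_{\rm comp}$ is finite.*

For two elliptic curves it says that
$$[(P,P')]-[(P,0)]-[(0,P')]+[(0,0)]$$
is torsion for all rational points $P,P'$. The first nontrivial case is that of two curves of rank one.

### Previous results

Isogenous curves of rank one are easy to treat [GL1]. For non-isogenous curves of positive rank, the results I know of concern special pairs.

* Prasanna and Srinivas used Heegner points to treat two pairs of rank one curves. Their method needs equal conductors and is applied case by case (see [Lo], [GL1]).
* Love [Lo] treated pairs of rank one curves in an explicit two-parameter family.
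* Gazaki and Love [GL1] gave a criterion using rational points on hyperelliptic curves. It succeeded for 2602 of the 4950 tested pairs of rank one curves with full rational 2-torsion, and for many pairs of higher rank. Further examples are in [GL2].

### New results

A *newform* will mean a weight two newform on some $\Gamma_0(N_f)$. Its abelian variety is $A_f/\mathbf Q$, and $r(f)=\mathrm{ord}_{s=1}L(f,s)$. A subscript $\mathbf Q$ on a group means $\otimes\mathbf Q$. Curves are smooth, projective and geometrically connected.

**Theorem A.** *Let $C_1,\dots,C_n$ be curves over $\mathbf Q$. Suppose that each Jacobian is $\mathbf Q$-isogenous to a product of varieties $A_f$ with $r(f)\le1$. Then $F^2(C_1\times\dots\times C_n)_{\rm comp}$ is finite.*

By modularity [BCDT], this proves the conjecture for **every product of elliptic curves over $\mathbf Q$ of analytic rank at most one**. There is no condition on conductors, torsion or isogenies.

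Theorem A follows from a statement about arbitrary curves. For a curve $C/\overline{\mathbf Q}$ with Jacobian $J_C$, let $R(C)\subset J_C(\overline{\mathbf Q})_{\mathbf Q}$ be the span of all $u(A_f(\mathbf Q))$. Here $r(f)\le 1$, and $u:A_f\to J_C$ is any homomorphism over $\overline{\mathbf Q}$.

**Theorem B.** *If $a\in R(C)$ and $a'\in R(C')$, then $a\times a'=0$ in $\mathrm{CH}_0(C\times C')_{\mathbf Q}$.*

For an elliptic curve $E/\mathbf Q$ of any rank, $R(E)$ is infinite-dimensional, since $E$ has infinitely many quadratic twists of analytic rank one [BFH].

To state the two ingredients, write $X=X_0(N)$ and $J=J_0(N)$. For $y\in X(\mathbf C)$, let $\langle y\rangle\in J(\mathbf C)_{\mathbf Q}$ be the class of $y-\infty$.

**Theorem C.** *Let $y_1,y_2\in X(\overline{\mathbf Q})$ have complex multiplication by orders in the same imaginary quadratic field $K$. Let $H$ be a ring class field of $K$ over which both are defined. Then*
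$$\sum_{\rho\in \mathrm{Gal}(H/\mathbf Q)}\langle y_1^\rho\rangle\times\langle y_2^\rho\rangle=0\quad\text{in }\mathrm{CH}_0\big((X\times X)_{\mathbf C}\big)_{\mathbf Q}.$$

**Theorem D.** *Let $8\mid M$, and let $\mathcal C$ be a nontrivial coset of the squares in $(\mathbf Z/M)^\times$. Let $F=\sum c(n)q^n$ and $F'=\sum c'(n)q^n$ be nonzero holomorphic modular forms of half-integral weights at least $3/2$. Suppose that each has a nebentypus, level dividing a power of $M$, and coefficients in a number field. Suppose also that both are supported on integers $n$ with $n\bmod M\in\mathcal C$. Then $c(n)c'(n)\ne0$ for infinitely many squarefree $n$.*

**Corollary E.** *If $r(f)=r(f')=1$, there are infinitely many fundamental discriminants $D<0$ such that all primes dividing $N_fN_{f'}$ split in $\mathbf Q(\sqrt D)$ and*
$$L(f\otimes\chi_D,1)\,L(f'\otimes\chi_D,1)\ne0.$$

The existence of even one common nonvanishing quadratic twist is a well-known problem, surveyed in [Di]. For elliptic curves, Diaconu [Di] recently deduced it from Goldfeld's conjecture. That conjecture has been announced in [OA], and the required part follows from [Sm] and [BT] for curves with abelian two-division field. Our proof uses none of these works, and it allows arbitrary Hecke fields.

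We do not prove the full Bloch–Beilinson conjecture, and we do not treat $A_f(\mathbf Q)$ when $r(f)\ge2$.

### Method and credit

The strategy resembles that of Geng's proofs of the class number one theorem [Ge]. There, an automorphic vanishing theorem forces class group traces of CM points into the identity fiber of a parametrization. One then shows that CM points exhaust the object under study.

We work in dimension two, with the parametrization $(y_1,y_2)\mapsto\langle y_1\rangle\times\langle y_2\rangle$ with values in the Albanese kernel. In [Ge] the vanishing requires rank at least two. Here it holds in every rank (Theorem C), so it can be used in rank one, where Heegner points exhaust the Mordell–Weil group up to finite index. This exhaustion is loosely analogous to Geng's degree count. It must be achieved with one CM field for both factors, which Theorem D provides.

The idea of using Heegner points for this conjecture is due to Prasanna and Srinivas. The dichotomy argument in §3.4 is modelled on Roberts's multiplicity formula for Yoshida packets [Ro]. The reduction modulo $2$ in §4 is due to Ono and Skinner [OS].

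## 2. Results used for Theorem C

Let $V=M_2(\mathbf Q)$ with quadratic form $Q=\det$, of signature $(2,2)$. The group
$$G=\mathrm{GSpin}(V)=\{(g_1,g_2)\in \mathrm{GL}_2\times \mathrm{GL}_2:\det g_1=\det g_2\}$$
acts by $x\mapsto g_1xg_2^{-1}$. Its symmetric domain is $\mathcal D=(\mathfrak h\times\mathfrak h)\sqcup(\bar{\mathfrak h}\times\bar{\mathfrak h})$. The point $z=(\tau_1,\tau_2)$ corresponds to the isotropic line spanned by $\binom{\tau_1}{1}(1,-\tau_2)$. A nonzero $x\in V$ is orthogonal to $z$ exactly when $\det x>0$ and $x\tau_2=\tau_1$.

For $x\in V^2$, let $Q(x)\in\mathrm{Sym}_2(\mathbf Q)$ be the moment matrix, $G_x$ the stabilizer, and $\mathcal D_x$ the set of $z\in \mathcal D$ orthogonal to both entries of $x$. If $Q(x)>0$, then $\mathcal D_x$ consists of two conjugate points, and $G_x$ is the multiplicative group of an imaginary quadratic field. For each $T>0$, the set of $x$ with $Q(x)=T$ is a single $G(\mathbf Q)$-orbit.

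Let $\Omega$ be the Weil representation of $\mathrm{Sp}_4(\mathbf A_f)$ on the Schwartz space $\mathcal S=\mathcal S(V(\mathbf A_f)^2)$. We use the additive character of $\mathbf A_f$ that equals $e^{-2\pi i b}$ on $b\in\mathbf Q$. The representation $\Omega$ commutes with the linear action of $G(\mathbf A_f)$.

**(K) Modularity of special cycles** (Borcherds [Bo], W. Zhang [ZW], Bruinier–Raum [BR]; we use the formulation in [HM, Theorem A and §2.3]). Let $L\subset V$ be a lattice on which $Q$ is integral. Let $U_L\subset G(\mathbf A_f)$ be the subgroup of units of the Clifford algebra of $\widehat L$, and let $\mathcal M_L$ be the Shimura stack of level $U_L$, with tautological bundle $\omega$.

For $T\in \mathrm{Sym}_2(\mathbf Q)$ and $\mu\in(L^\vee/L)^2$ there is a special cycle $Z(T,\mu)$, empty unless $T\ge0$. If $T=Q(x)>0$, its complex points form the orbifold
$$G_x(\mathbf Q)\backslash\big(\mathcal D_x\times\{g\in G(\mathbf A_f):g^{-1}x\in\mu+\widehat L^2\}\big)/U_L. \tag{1}$$
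Put $C(T,\mu)=c_1(\omega^{-1})^{2-\mathrm{rank}\,T}\cdot Z(T,\mu)$. For every $\mathbf Q$-linear map $\iota:\mathrm{CH}^2(\mathcal M_L)_{\mathbf Q}\to\mathbf C$, the series $\sum_T\iota(C(T,\mu))q^T$ are the components of a holomorphic Siegel modular form of genus two and weight two, for the dual Weil representation of $\mathrm{Sp}_4(\mathbf Z)$.

**(R) The unramified theta correspondence** (Rallis [Ra]). Let $p$ be odd and let $\Phi_p^0$ be the indicator function of $M_2(\mathbf Z_p)^2$. For each $h$ in the spherical Hecke algebra of $\mathrm{Sp}_4(\mathbf Q_p)$, there is an $h'$ in that of $\mathrm{SO}(V)(\mathbf Q_p)$ with $\Omega(h)\Phi_p^0=h'\Phi_p^0$. Their Satake transforms satisfy $\widehat{h'}(t)=\widehat h(t\oplus1)$ for semisimple $t\in \mathrm{SO}_4(\mathbf C)$.

**(P) Poles and theta lifts** (Kudla–Rallis [KR1, Theorem 7.2.5]; see also [KRS]). Let $\sigma$ be an irreducible cuspidal automorphic representation of $\mathrm{Sp}_4(\mathbf A)$. Suppose its partial degree five $L$-function has a pole at $s=1$. Then $\sigma$ has a nonzero theta lift to a four-dimensional quadratic space over $\mathbf Q$ of square discriminant. In particular, there is such a space $V'$ for which every $\sigma_v$ is a quotient of the Weil representation attached to $V'_v$.

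**(T) Theta dichotomy** ([KR2] at finite places; [SZ, Theorem 1.10 and §7] at all places). Let $v$ be a place of $\mathbf Q$. No irreducible admissible representation of $\mathrm{Sp}_4(\mathbf Q_v)$ is a quotient of the Weil representations of both a split and an anisotropic four-dimensional quadratic space. Indeed, the first occurrence dimensions in these two Witt towers have sum at least $12$.

## 3. Proof of Theorem C

### 3.1. Reduction to Hecke eigenfunctionals

In this section we work over $\mathbf C$. Let $Y=Y_0(N)$, and let $W\subset \mathrm{CH}_0(X\times X)_{\mathbf Q}$ be the image of $J(\mathbf C)_{\mathbf Q}\otimes J(\mathbf C)_{\mathbf Q}$.

The rule $(y_1,y_2)\mapsto\langle y_1\rangle\times\langle y_2\rangle$ is induced by a correspondence, so it respects rational equivalence. By the Manin–Drinfeld theorem it kills every point with a cuspidal coordinate. The localization sequence therefore gives a map
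$$\kappa:\mathrm{CH}_0(Y\times Y)_{\mathbf Q}\to W.$$

The operators $T_p$ with $p\nmid N$ generate a finite-dimensional semisimple commutative algebra $\mathbf T\subset\mathrm{End}(J)_{\mathbf Q}$. Through correspondences, $W$ is a $\mathbf T\otimes\mathbf T$-module. Hence $\mathrm{Hom}_{\mathbf Q}(W,\mathbf C)$ is a finite direct sum of eigenspaces, indexed by pairs $(f,f')$ of newforms of level dividing $N$. It suffices to show that every eigenfunctional $\lambda$ kills the cycle in Theorem C. Fix such a $\lambda$ and its pair $(f,f')$.

Write $Y(\mathbf C)=\mathrm{GL}_2(\mathbf Q)\backslash\big((\mathbf C\smallsetminus\mathbf R)\times \mathrm{GL}_2(\mathbf A_f)\big)/U_0(N)$, and put
$$s(z,g)=\lambda\kappa\big([\tau_1,g_1],[\tau_2,g_2]\big).$$
This function is defined for all $g\in\mathrm{GL}_2(\mathbf A_f)^2$. It is invariant under the center and under $U_0(N)^2$. For $p\nmid N$, it is a $T_p$-eigenfunction in each variable, with eigenvalues $a_p(f)$ and $a_p(f')$.

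Now restrict $s$ to $G(\mathbf A_f)$. For a diagonal $u\in G(\mathbf Q_p)$, the double cosets of $u$ under $G(\mathbf Z_p)$ and under $\mathrm{GL}_2(\mathbf Z_p)^2$ have a common set of coset representatives. So for $p\nmid N$, the function $s$ is a spherical Hecke eigenfunction for $\mathrm{SO}(V)(\mathbf Q_p)=G(\mathbf Q_p)/\mathbf Q_p^\times$. Its Satake parameter is
$$t_p=t_{f,p}\otimes t_{f',p}\in \mathrm{SO}_4(\mathbf C),$$
where $t_{f,p},t_{f',p}\in\mathrm{SL}_2(\mathbf C)$ are the Satake parameters of $f,f'$.

### 3.2. The generating series

Fix a Haar measure on $G(\mathbf A_f)$. For $\Phi\in\mathcal S$ and $T=Q(x)>0$, define
$$a_T(\Phi)=\sum_{z\in\mathcal D_x}\int_{G_x(\mathbf Q)\backslash G(\mathbf A_f)}\Phi(g^{-1}x)\,s(z,g)\,dg,\qquad \Theta(\Phi)=\sum_{T>0}a_T(\Phi)q^T. \tag{2}$$
The integrand is locally constant and compactly supported, since (1) is finite.

**Lemma 1.** *The series $\Theta(\Phi)$ is a holomorphic Siegel cusp form of weight two, and*
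$$\Theta(\Omega(\gamma)\Phi)=\Theta(\Phi)|_2\gamma^{-1}\qquad(\gamma\in \mathrm{Sp}_4(\mathbf Q)). \tag{3}$$

*Proof.* Take $L=mM_2(\mathbf Z)$ with $N\mid m$. For sufficiently divisible $m$, the function $\Phi$ is a linear combination of the indicator functions $\Phi_\mu$ of the cosets $\mu+\widehat L^2$.

Elements of $U_L$ are congruent to scalars modulo $m$, so there is a finite map $\pi:\mathcal M_{L,\mathbf C}\to Y\times Y$. Comparing (1) with (2) gives
$$a_T(\Phi_\mu)=\mathrm{vol}(U_L)\,\lambda\kappa\,\pi_*C(T,\mu)\qquad(T>0).$$

The bundle $\omega$ is pulled back from level one, where $\Delta(\tau_1)\Delta(\tau_2)$ trivializes $\omega^{12}$. Thus $C(T,\mu)=0$ unless $T>0$. Now (K) shows that $\Theta(\Phi)$ is a holomorphic modular form and that (3) holds for $\gamma\in\mathrm{Sp}_4(\mathbf Z)$.

For $n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ with $b\in\mathrm{Sym}_2(\mathbf Q)$, the definition gives
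$$a_T(\Omega(n(b))\Phi)=e^{-2\pi i\,\mathrm{tr}(bT)}a_T(\Phi).$$
This is (3) for $n(b)$. These elements and $\mathrm{Sp}_4(\mathbf Z)$ generate $\mathrm{Sp}_4(\mathbf Q)$, which proves (3).

By (3), every translate of $\Theta(\Phi)$ has Fourier expansion supported on $T>0$. So $\Theta(\Phi)$ is cuspidal. ∎

### 3.3. Hecke eigenvalues

For $u\in G(\mathbf Q_p)$, replacing $\Phi$ by $u\Phi$ in (2) has the same effect as replacing $s(z,g)$ by $s(z,gu^{-1})$. Also, $t_p$ is conjugate to $t_p^{-1}$. Hence, for $p\nmid N$ and every $h'$ in the spherical Hecke algebra of $\mathrm{SO}(V)(\mathbf Q_p)$,
$$\Theta(h'\Phi)=\widehat{h'}(t_p)\,\Theta(\Phi)\qquad(\Phi\in\mathcal S). \tag{4}$$

### 3.4. The series vanishes

**Proposition 2.** *We have $\Theta(\Phi)=0$ for every $\Phi\in\mathcal S$.*

*Proof.* By Lemma 1,
$$\varphi_\Phi(g_\infty,g_f)=\big(\Theta(\Omega(g_f)\Phi)|_2\,g_\infty\big)(i1_2)$$
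is a cusp form on $\mathrm{Sp}_4(\mathbf Q)\backslash\mathrm{Sp}_4(\mathbf A)$. The map $\Phi\mapsto\varphi_\Phi$ is $\mathrm{Sp}_4(\mathbf A_f)$-equivariant.

Suppose $\Theta(\Phi)\ne0$. Choose an irreducible cuspidal representation $\sigma$ onto which $\varphi_\Phi$ has nonzero orthogonal projection. The projection is equivariant, so $\sigma$ has the following properties.

1. For every prime $p$, $\sigma_p$ is a quotient of the Weil representation of the *split* space $V_p$.
2. The component $\sigma_\infty$ is the irreducible lowest weight module of scalar weight two. This module is a quotient of the Weil representation of a *definite* four-dimensional space, where it is generated by the Gaussian [KV].
3. Let $S$ be a finite set containing $\infty$ and the primes dividing $2N$, such that $\Phi$ has the factor $\Phi_p^0$ at each $p\notin S$. By (R) and (4), $\sigma_p$ is unramified with parameter $t_p\oplus1$ for $p\notin S$.

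Property 3 gives, in the unitary normalization,
$$L^S(s,\sigma)=\zeta^S(s)\,L^S(s,f\times f').$$
The Rankin–Selberg factor has no zero at $s=1$ [Sha]. So $L^S(s,\sigma)$ has a pole there.

Let $V'$ be the space provided by (P). Since it has square discriminant, it is similar to the norm form of a quaternion algebra $B/\mathbf Q$. By property 1 and (T), $B$ is split at every prime. By property 2 and (T), $B$ is ramified at $\infty$. But a quaternion algebra is ramified at an even number of places. This is a contradiction. ∎

### 3.5. Isolating one Galois orbit

Fix $K\subset\mathbf C$, and write $y_j=[\tau_j,1]$ with $\tau_j\in K\cap\mathfrak h$. Define embeddings $\iota_j:K\to M_2(\mathbf Q)$ by
$$\iota_j(k)\binom{\tau_j}{1}=k\binom{\tau_j}{1}.$$
Choose $\gamma\in\mathrm{GL}_2(\mathbf Q)$ with $\gamma\tau_2=\tau_1$. Then $\iota_1=\gamma\iota_2\gamma^{-1}$.

Put $z=(\tau_1,\tau_2)$. The vectors of $V$ orthogonal to $z$ form the positive definite plane $\gamma\iota_2(K)$. Let $x$ be a basis of this plane, and let $T=Q(x)$. Then
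$$\mathcal D_x=\{z,\bar z\},\qquad G_x(\mathbf A_f)=\{(\iota_1(k),\iota_2(k)):k\in \mathbf A_{K,f}^\times\}.$$

Let $U=G(\mathbf A_f)\cap U_0(N)^2$. The orbit map from $G$ to the variety $\{Q=T\}\subset V^2$ is smooth and surjective with connected stabilizer, so it is open on finite adelic points. Thus $Ux$ is compact and open in $\{Q=T\}(\mathbf A_f)$. Choose $\Phi\in\mathcal S$ whose restriction to this closed subset of $V(\mathbf A_f)^2$ is the indicator function of $Ux$.

Then $g\mapsto\Phi(g^{-1}x)$ is the indicator function of $G_x(\mathbf A_f)U$. Since $s$ is right $U$-invariant, the equation $a_T(\Phi)=0$ becomes
$$\int_{G_x(\mathbf Q)\backslash G_x(\mathbf A_f)}\big(s(z,k)+s(\bar z,k)\big)\,dk=0. \tag{5}$$

By Shimura reciprocity, the pair $([\tau_1,\iota_1(k)],[\tau_2,\iota_2(k)])$ runs uniformly through the pairs $(y_1^\rho,y_2^\rho)$ with $\rho\in\mathrm{Gal}(H/K)$. Replacing $z$ by $\bar z$ applies complex conjugation to both points, which gives the other coset in $\mathrm{Gal}(H/\mathbf Q)$. So (5) says that $\lambda$ kills the cycle in Theorem C. This holds for every eigenfunctional $\lambda$, and Theorem C follows. ∎

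## 4. Proof of Theorem D

**Lemma 3.** *Let $P,P'$ be functions from $\{0,1,2\}^k$ to a field, neither identically zero. Suppose that for each function and each $i$, the three slices $e_i=0,1,2$ satisfy a linear relation whose three coefficients are all nonzero. Then $P(e)P'(e)\neq0$ for some $e$.*

*Proof.* We use induction on $k$, the case $k=0$ being trivial. If two of the slices $e_1=0,1,2$ of $P$ vanished identically, so would the third. Hence at most one does, and the same is true of $P'$. For some value of $e_1$, both slices are therefore nonzero. Apply the inductive hypothesis to these two slices. ∎

**Step 1: reduction modulo 2.** Choose a number field containing the coefficients and nebentypus values of both forms. Let $\mathfrak p$ be a prime above $2$, and let $\mathcal O$ be the completed ring of integers at $\mathfrak p$.

Put $\theta=\sum_{n\in\mathbf Z}q^{n^2}$. The product $F\theta$ has integral weight $w\ge2$ and a nebentypus $\chi$. Its coefficients have bounded denominators, and hence so do those of $F$. Rescale $F$ so that its coefficients lie in $\mathcal O$ and are not all in $\mathfrak p$. Since $\theta\equiv1\pmod 2$, we have $F\theta\equiv F\pmod{\mathfrak p}$.

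Let $A$ be the $\mathcal O$-algebra generated by the $T_\ell$ with $\ell\nmid M$, acting on the space of forms with the weight, level and nebentypus of $F\theta$. It is reduced and finite free over $\mathcal O$. Define the $\mathcal O$-linear map
$$\eta:A\to\mathcal O/\mathfrak p,\qquad \eta(T)=a_1(T(F\theta))\bmod\mathfrak p.$$
Then $\eta(T_n)=c(n)\bmod \mathfrak p$ whenever $(n,M)=1$. In particular $\eta\ne0$. Also $\eta(1)=0$, because $1\notin\mathcal C$.

**Step 2: Galois representations.** Let $\Gamma$ be the Galois group of the maximal extension of $\mathbf Q$ unramified outside $M\infty$. Each system of eigenvalues of $A$ has a two-dimensional $2$-adic representation of $\Gamma$. This is due to Eichler–Shimura and Deligne for cusp forms; for Eisenstein series it is a sum of two characters.

By Chebotarev's theorem, their traces combine to a continuous function $t:\Gamma\to A$ with $t(\mathrm{Frob}_\ell)=T_\ell$. They share a determinant $d:\Gamma\to\mathcal O^\times$, with $d(\mathrm{Frob}_\ell)=\chi(\ell)\ell^{w-1}$. The Cayley–Hamilton theorem gives
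$$t(ux^2v)-t(x)\,t(uxv)+d(x)\,t(uv)=0\qquad(u,x,v\in\Gamma). \tag{6}$$
Define $A',\eta',t',d'$ in the same way from $F'$.

**Step 3: a prime for each form.** By (6), a product of two values of $t$ is an $\mathcal O$-linear combination of values of $t$. So $A$ is spanned by $1$ and the values of $t$. Since $\eta\neq0$ and $\eta(1)=0$, there is a $g\in\Gamma$ with $\eta(t(g))\ne0$.

The function $\eta\circ t$ is locally constant, so we may take $g=\mathrm{Frob}_\ell$. Then $c(\ell)\neq0$, and so $\ell\bmod M\in\mathcal C$. Similarly, $\eta'(t'(g'))\ne0$ for some $g'=\mathrm{Frob}_{\ell'}$ with $\ell'\bmod M\in\mathcal C$.

Since $8\mid M$, every quadratic character of $\Gamma$ has conductor dividing $M$. It therefore takes the same value at $g$ and $g'$. It follows that $g^{-1}g'$ lies in the closure of the subgroup generated by squares. As $\eta'\circ t'$ is locally constant, we may move $g'$ slightly and assume that
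$$g'=g\,x_1^2\cdots x_k^2\qquad(x_i\in\Gamma).$$

**Step 4: a common index.** For $e\in\{0,1,2\}^k$, put
$$g_e=g\,x_1^{e_1}\cdots x_k^{e_k},\qquad P(e)=\eta\Big(t(g_e)\prod_{i:\,e_i=1}t(x_i)\Big).$$
Define $P'(e)$ by the same formula with $\eta',t'$. Then $P(0,\dots,0)\ne0$ and $P'(2,\dots,2)\ne0$. By (6),
$$P|_{e_i=2}-P|_{e_i=1}+d(x_i)\,P|_{e_i=0}=0,$$
and likewise for $P'$ with $d'$. Since $d(x_i)$ and $d'(x_i)$ are units, Lemma 3 gives an $e$ with $P(e)P'(e)\ne0$.

Let $\gamma_0,\dots,\gamma_m$ be the list consisting of $g_e$ and those $x_i$ with $e_i=1$. By Chebotarev's theorem there are distinct, arbitrarily large primes $\ell_0,\dots,\ell_m$ with
$$t(\mathrm{Frob}_{\ell_j})\equiv t(\gamma_j)\pmod{\mathfrak pA},\qquad t'(\mathrm{Frob}_{\ell_j})\equiv t'(\gamma_j)\pmod{\mathfrak pA'}.$$
For $n=\ell_0\cdots\ell_m$ we have $T_n=\prod_j T_{\ell_j}$. Hence $c(n)$ and $c'(n)$ reduce to $P(e)$ and $P'(e)$ modulo $\mathfrak p$, and both are nonzero. ∎

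## 5. One CM field for two newforms

Let $f$ be a newform. For $D<0$ and $b\bmod 2N_f$ with $b^2\equiv D\pmod{4N_f}$, let $P_{D,b}$ be the Heegner divisor on $X_0(N_f)$ defined in [GKZ]. Let $z_{D,b}(f)\in A_f(\mathbf Q)_{\mathbf Q}$ be the image of $P_{D,b}+P_{D,-b}$, made of degree zero by subtracting a multiple of $\infty$. We use four known results.

**(H1)** If $r(f)\le1$, then $A_f(\mathbf Q)_{\mathbf Q}$ has dimension $r(f)$ over the Hecke field of $f$ ([GZ], [KL]; see [ZS, Theorem A]).

**(H2)** Suppose $r(f)=1$, $D$ is odd and fundamental, and all primes dividing $N_f$ split in $\mathbf Q(\sqrt D)$. Then $z_{D,b}(f)\ne0$ if and only if $L(f\otimes\chi_D,1)\ne0$. This is the Gross–Zagier formula [GZ]; since $f$ has sign $-1$, the two summands have the same image.

**(H3)** If $f$ has sign $-1$ and $M\geq1$, there is a fundamental $D<0$ such that all primes dividing $M$ split in $\mathbf Q(\sqrt D)$ and $L(f\otimes\chi_D,1)\ne0$ (Waldspurger; see [BFH]).

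**(H4)** For each linear map $\nu:A_f(\mathbf Q)_{\mathbf Q}\to\mathbf Q$, the series
$$h_b(\tau)=\sum_{D<0,\ D\equiv b^2\ (4N_f)}\nu(z_{D,b}(f))\,q^{|D|/4N_f}$$
are the theta components of a Jacobi form of weight $2$ and index $N_f$ ([GKZ], [Bo]).

**Proposition 4.** *Let $r(f)=r(f')=1$ and $M=8N_fN_{f'}$. There are infinitely many fundamental $D<0$ such that all primes dividing $M$ split in $\mathbf Q(\sqrt D)$, and such that $z_{D,b}(f)\ne0$ and $z_{D,b'}(f')\ne0$ for some $b,b'$.*

*Proof.* Let $\mathcal C$ be the coset of $-1$ modulo squares in $(\mathbf Z/M)^\times$. It is nontrivial. For squarefree $n>0$, we have $n\bmod M\in\mathcal C$ exactly when all primes dividing $M$ split in $\mathbf Q(\sqrt{-n})$. In that case $-n$ is an odd fundamental discriminant.

By (H2) and (H3), there are $D_0,b_0,\nu$ with $|D_0|\bmod M\in\mathcal C$ and $\nu(z_{D_0,b_0}(f))\neq0$. Note that $b_0$ is a unit modulo $2N_f$. For a Dirichlet character $\psi$ modulo $2N_f$, put
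$$F_\psi(\tau)=\sum_{b\bmod 2N_f}\psi(b)\,h_b(4N_f\tau).$$
By Fourier inversion on $(\mathbf Z/2N_f)^\times$, the coefficient of $q^{|D_0|}$ in $F_\psi$ is nonzero for some $\psi$. Fix this $\psi$.

An element of $\Gamma_0(4N_f)\cap\Gamma^0(4N_f)$ with upper left entry $a$ sends $h_b$ to $h_{ab}$, up to a theta multiplier independent of $b$ ([EZ, §5], [Shi, Proposition 2.1]). Hence $F_\psi$ is a modular form of weight $3/2$ on $\Gamma_0(16N_f^2)$ with a nebentypus.

Let $F$ be obtained from $F_\psi$ by keeping only the terms $q^n$ with $n\bmod M\in\mathcal C$. The indicator function of $\mathcal C$ is a linear combination of real characters modulo $M$, and twisting by these preserves the nebentypus. So $F$ is nonzero and satisfies the hypotheses of Theorem D.

Construct $F'$ from $f'$ in the same way. Theorem D gives infinitely many squarefree $n$ at which both forms have a nonzero coefficient. Take $D=-n$. ∎

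Corollary E follows from Proposition 4 and (H2).

## 6. Proofs of Theorems B and A

We use the standard fact that extension of the ground field is injective on Chow groups with rational coefficients [Bl, Appendix to Lecture 1].

**Proof of Theorem B.** By bilinearity and (H1), we may assume that $a=u(P)$ and $a'=u'(P')$, where $P\in A_f(\mathbf Q)$, $P'\in A_{f'}(\mathbf Q)$ and $r(f)=r(f')=1$.

Put $N=N_fN_{f'}$. Let $\phi:J\to J_0(N_f)\to A_f$ and $\phi':J\to J_0(N_{f'})\to A_{f'}$ be the natural maps. Choose $D$ by Proposition 4, and put $K=\mathbf Q(\sqrt D)$.

Let $\mathcal H\subset J(\overline{\mathbf Q})_{\mathbf Q}$ be the span of the classes $\langle y\rangle$, where $y$ has complex multiplication by an order in $K$. This space is Galois-stable. Let $\mathcal H_0$ be its subspace of $\mathrm{Gal}(\overline{\mathbf Q}/\mathbf Q)$-invariants. For $\xi,\xi'\in\mathcal H$ and a sufficiently large ring class field $H$, Theorem C and bilinearity give
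$$\sum_{\rho\in\mathrm{Gal}(H/\mathbf Q)}\xi^\rho\times\xi'^\rho=0.$$
In particular,
$$\xi\times\xi'=0\qquad(\xi,\xi'\in\mathcal H_0). \tag{7}$$

We claim that $\phi(\mathcal H_0)=A_f(\mathbf Q)_{\mathbf Q}$. By (H1), the right side is spanned by the Hecke translates of the nonzero point $z_{D,b}(f)$. These translates are images of divisors on $X_0(N_f)$ supported on cusps and on points with complex multiplication by $K$. Each such CM point lifts to a point of $X$ with complex multiplication by $K$. So $A_f(\mathbf Q)_{\mathbf Q}\subset\phi(\mathcal H)$. Averaging a preimage over its Galois orbit proves the claim. The same holds for $f'$.

Write $P=\phi(\xi)$ and $P'=\phi'(\xi')$ with $\xi,\xi'\in\mathcal H_0$. The homomorphisms of Jacobians $u\phi$ and $u'\phi'$ are induced by correspondences $\alpha$ from $X$ to $C$ and $\alpha'$ from $X$ to $C'$. By (7),
$$a\times a'=(\alpha\times\alpha')_*(\xi\times\xi')=0.\qquad∎$$

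**Proof of Theorem A.** Choose $e_i\in\mathrm{CH}_0(C_i)_{\mathbf Q}$ of degree one, so that
$$\mathrm{CH}_0(C_i)_{\mathbf Q}=\mathbf Qe_i\oplus J_{C_i}(\mathbf Q)_{\mathbf Q}.$$
The hypothesis gives $J_{C_i}(\mathbf Q)_{\mathbf Q}\subset R(C_i)$. By Theorem B, every external product with at least two factors of degree zero vanishes rationally. An element of $F^2(Z)_{\rm comp}$, where $Z=C_1\times\dots\times C_n$, is therefore equal in $\mathrm{CH}_0(Z)_{\mathbf Q}$ to
$$m\,e_1\times\dots\times e_n+\sum_i e_1\times\dots\times a_i\times\dots\times e_n,$$
with $m\in\mathbf Q$ and $a_i\in J_{C_i}(\mathbf Q)_{\mathbf Q}$.

Its degree is $m$, so $m=0$. Its Albanese image is then $(a_1,\dots,a_n)$, so every $a_i=0$. Thus $F^2(Z)_{\rm comp}$ is torsion. It is finitely generated by the Mordell–Weil theorem, and hence finite. ∎
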